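\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\one}{\mathbf 1}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\mm}{\mathfrak m}
\newcommand{\hh}{\mathfrak h}
\DeclareMathOperator{\supp}{supp}

\title{Invariant metrics with Hardy--Littlewood maximal inequalities
on groups of exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every finitely generated group of exponential growth has a
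left-invariant metric whose balls satisfy the maximal inequality and the
pointwise ergodic theorem in $L^p$, for all $p>1$ and all
probability-preserving actions. At large scales the metric can be taken
within a factor $1+\varepsilon$ of any prescribed word metric.

On every non-amenable group we find a word metric for which the centered
Hardy--Littlewood maximal operator is bounded on $\ell^p$ for all $p>1$.
If the group is non-amenable, or contains a metabelian subgroup of
exponential growth, we also obtain weak type $(1,1)$ for a left-invariant
metric that is bi-Lipschitz equivalent to the word metric.
\end{abstract}

\section{Introduction}

\subsection{Background}
Let $G$ be an infinite group with a finite symmetric generating set $S$.
We write $|g|$ for the word length, $d_S(x,y)=|x^{-1}y|$ for the word metric,
and $B_r=\{g:|g|\le r\}$ for real $r\ge0$. By submultiplicativity, the limit
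\[
 h=\lim_{r\to\infty}r^{-1}\log|B_r|
\]
exists, and $|B_r|\ge e^{hr}$ for integers $r$. The group has
{\it exponential growth} if $h>0$. Throughout, $\mu$ is the uniform
probability measure on $B_1$, and $s=|B_1|$. The letter $C$ denotes a
constant that may change from line to line.

By an {\it action} we mean a measure-preserving right action of $G$ on a
$\sigma$-finite measure space $(X,\mm)$. A function $a\in\ell^1(G)$ acts on
functions on $X$ by
\[
 af(x)=\sum_{g\in G}a(g)f(xg).
\]
We write convolution as a product, so that $(ab)f=a(bf)$, and we identify
$g$ with the point mass at $g$. We put $\check a(g)=a(g^{-1})$ and call $a$
{\it symmetric} if $\check a=a$. When $\mm$ is a probability measure, $\E$
is the conditional expectation onto the invariant functions.

Let $d$ be a left-invariant metric on $G$ with finite balls, and let
$\beta_r$ be the uniform probability measure on $\{g:d(e,g)\le r\}$. Put
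\[
 M_df=\sup_{r\ge0}\beta_r|f|.
\]
For $X=G$ with counting measure, this is the centered Hardy--Littlewood
maximal operator. It has {\it weak type} $(p,p)$ if
$\mm\{M_df>\lambda\}\le C\lambda^{-p}\|f\|_p^p$ for all $f$ and $\lambda>0$.

\bigskip

Two basic problems concern these averages. The {\it Hardy--Littlewood
problem} asks which maximal inequalities $M_d$ satisfies on $G$; see
Fujiwara and Nevo~\cite{FN}. The {\it ball averaging problem} asks whether
$\beta_rf\to\E f$ almost everywhere in probability-preserving actions; see
Nevo's survey~\cite{Nevo}. For word metrics on groups of polynomial growth,
both have positive answers in $L^1$ \cite[\S5]{Nevo}.

For exponential growth, the positive results in the literature rely on
special geometry or harmonic analysis. Weak type $(1,1)$ holds on free
groups~\cite{RT,NT} and on non-elementary hyperbolic groups~\cite{FN}.
Estimates of type $L(\log L)^c$ hold, for suitable metrics, on lattices in
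semisimple Lie groups and on right-angled Artin, Coxeter and braid
groups~\cite{FN}. Ergodic theorems for spheres or balls have been proved
for free groups~\cite{NS}, for certain metrics on hyperbolic
groups~\cite{BN}, and for lattices~\cite{GN}. Lindenstrauss's
theorem~\cite{Lin} applies to every amenable group, but to a sparse
sequence of F{\o}lner sets, not to all the balls of a metric.

Recently Fujiwara~\cite{F} showed that $M_d$ need not have weak type
$(p,p)$ for any finite $p$. His discrete examples are particular word
metrics on the lamplighter group and on $\mathrm{BS}(1,n)$. He points out
that the argument is sensitive to the metric \cite[\S5.2]{F}. This raises
the question of whether such a failure can be forced by the large-scale
geometry of a group. We show that, for exponential growth and $p>1$, it
never is.

\subsection{Main results}

\begin{maintheorem}[Groups of exponential growth]\label{thm:A}
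Let $G$ have exponential growth, let $S$ be any finite symmetric generating
set, and let $\varepsilon>0$. There are a left-invariant metric $d$ on $G$
and a constant $L$ with
\[
 (1+\varepsilon)^{-1}d_S\le d\le d_S+L,
\]
such that the following hold for every $1<p<\infty$.
\begin{enumerate}
\item There is a constant $C_p$ such that $\|M_df\|_p\le C_p\|f\|_p$ in
every action. In particular, $M_d$ is bounded on $\ell^p(G)$.
\item In every probability-preserving action, and for every $f\in L^p$, we
have $\beta_rf\to\E f$ almost everywhere and in $L^p$ as $r\to\infty$.
\end{enumerate}
\end{maintheorem}

No hypothesis other than exponential growth is needed, and all radii are
included. Together with the case of polynomial growth, this gives a
positive solution of the ball averaging problem, for a suitable metric in
the quasi-isometry class of the word metric, on every finitely generated
group that is not of intermediate growth. The factor $1+\varepsilon$ cannot
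be replaced by $1+o(1)$; see Proposition~\ref{prop:sharp}.

The groups in \cite{F} are amenable. On a non-amenable group, the
Hardy--Littlewood inequality can always be achieved by a word metric.

\begin{maintheorem}[Word metrics on non-amenable groups]\label{thm:B}
Every finitely generated non-amenable group $G$ has a finite symmetric
generating set $T$ whose ball averages satisfy
\[
 \|\beta_n\|_{\ell^2(G)\to\ell^2(G)}\le\vartheta^n\qquad(n=0,1,2,\dots)
\]
for some $\vartheta<1$. Consequently $M_{d_T}$ is bounded on $\ell^p(G)$
for every $p>1$, and
\begin{equation}\label{eq:llogl}
 |\{M_{d_T}f>\lambda\}|\le C\sum_{x\in G}\frac{|f(x)|}{\lambda}
 \Bigl(1+\log^+\frac{|f(x)|}{\lambda}\Bigr).
\end{equation}
\end{maintheorem}

On an amenable group all these norms equal $1$, so the first assertion
characterizes non-amenability. Thom~\cite{Thom} proved that $\|\beta_1\|$
can be made arbitrarily small by a choice of generating set. That alone
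says nothing about large radii, where a ball may be dominated by an
amenable subgroup. For groups with property~(T), our proof also gives a
pointwise ergodic theorem with an exponential rate in weakly mixing actions
(Corollary~\ref{cor:T}).

Our third result concerns the endpoint $p=1$.

\begin{maintheorem}[Weak type $(1,1)$]\label{thm:C}
Let $G$ be a finitely generated group that is non-amenable, or that
contains a finitely generated metabelian subgroup of exponential growth.
Then $G$ has a left-invariant metric $d$, bi-Lipschitz equivalent to $d_S$,
for which $M_d$ has weak type $(1,1)$ on $G$.
\end{maintheorem}

Theorem~\ref{thm:C} applies to the lamplighter group, to
$\mathrm{BS}(1,n)$ with $n\ge2$, and to lattices in $\mathrm{Sol}$.

\subsection{Common mechanism}
A ball average is a uniform measure. The averages for which maximal
inequalities are available on an arbitrary group come from random walks,
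and they are far from uniform. In each theorem we choose the metric so that
the two can be compared.

For Theorem~\ref{thm:B} and the non-amenable case of Theorem~\ref{thm:C},
the balls are made from level sets of random walk probabilities. In the
other cases we construct the balls one at a time.

\begin{lemma}[Metrics with prescribed balls]\label{lem:metric}
Let $L\ge1$ be an integer and $L'\ge L$. Let $F_1,F_2,\dots$ be symmetric
subsets of $G$ with
\[
 B_{Ln}\subseteq F_n\subseteq B_{L'n},\qquad F_mF_n\subseteq F_{m+n},
\]
and put $F_0=\{e\}$. Then $d(x,y)=L\min\{n:x^{-1}y\in F_n\}$ is a
left-invariant metric whose balls about $e$ are the sets $F_n$. Moreover
$(L/L')\,d_S\le d\le d_S+L$.
\end{lemma}

\begin{proof}
The sets increase because $e\in F_1$. The symmetry of $F_n$ and the
inclusion $F_mF_n\subseteq F_{m+n}$ give the symmetry of $d$ and the triangle
inequality. The bounds follow from $B_{Ln}\subseteq F_n\subseteq B_{L'n}$.
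\end{proof}

Thus $F_n$ is forced to contain all products of earlier balls. We add
randomly chosen elements that outnumber the forced ones, so that $|F_n|$ is
comparable to
\begin{equation}\label{eq:N}
 N_n=\exp(\Lambda n-Kn^{3/4})
\end{equation}
for suitable constants $\Lambda$ and $K$. Put $w(x)=\exp(-Kx^{3/4}/4)$.
If $m\le n/2$, then $n^{3/4}-(n-m)^{3/4}\le\frac34m^{3/4}$. Hence
\begin{equation}\label{eq:jump}
 N_mN_{n-m}\le w(m)N_n\qquad(1\le m\le n/2).
\end{equation}
So a typical element of $F_n$ is one long random element, multiplied on
each side by short ones. We draw the long elements from measures that
satisfy a maximal inequality. Random sampling as a source of good ergodic
averages goes back to Bourgain~\cite{Bou}.

\bigskip

Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} are proved in
Sections~\ref{sec:A}, \ref{sec:B} and~\ref{sec:C}. Section~\ref{sec:remarks}
shows that the distortion in Theorem~\ref{thm:A} is necessary and lists
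what we leave open.

\section{Groups of exponential growth}\label{sec:A}

\subsection{Smoothing a lacunary sequence}
The first lemma shows that an arbitrary lacunary sequence of measures
satisfies a maximal inequality after a small amount of smoothing. The
argument for \eqref{eq:hopf} is the classical proof of Hopf's maximal
lemma; see~\cite{Garsia}.

\begin{lemma}[Smoothing]\label{lem:smooth}
Let $0<\eta<1$, and let $r_k>0$, $k\ge0$, satisfy $r_{k+1}\ge(1+\eta)r_k$.
Let $\mu_k$ be symmetric probability measures supported on $B_{r_k}$. There
are symmetric probability measures $\gamma_k$, supported on $B_{\eta r_k}$
and on the subgroup generated by $\bigcup_j\supp\mu_j$, such that
\[
 f\longmapsto\sup_k\gamma_k\mu_k\gamma_k|f|
\]
has weak type $(1,1)$ in every action, with a constant depending only on
$\eta$.
\end{lemma}

\begin{proof}
After splitting into a bounded number of subsequences, we may assume that
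$r_{k+1}\ge4r_k/\eta$. Put
\[
 P=\sum_{j\ge0}2^{-j-1}\mu_j,\qquad
 P_k=\sum_{j\le k}2^{-j-1}\mu_j,\qquad
 \rho_k=2^{-k-1}\sum_{i\ge0}P_k^i,
\]
and let $\rho_{-1}$ be the point mass at $e$. Since $P_k$ has mass
$1-2^{-k-1}$, each $\rho_k$ is a symmetric probability measure. We claim
that, for $f\ge0$,
\begin{equation}\label{eq:hopf}
 \lambda\,\mm\{\sup\nolimits_k\rho_kf>\lambda\}\le\|f\|_1.
\end{equation}

Define $u_0=0$ and $u_{N+1}=(f-\lambda+Pu_N)_+$. These functions are
integrable and increase with $N$. On $\Omega_N=\{u_N>0\}$ we have
$\lambda+u_N\le f+Pu_N$. Integrating over $\Omega_N$ gives
$\lambda\,\mm(\Omega_N)\le\|f\|_1$. On the other hand,
$u_{N+1}\ge f-\lambda+P_ku_N$, so
\[
 u_N\ge\sum_{i<N}P_k^i(f-\lambda)\longrightarrow2^{k+1}(\rho_kf-\lambda)
 \qquad(N\to\infty).
\]
Thus $\{\rho_kf>\lambda\}\subseteq\bigcup_N\Omega_N$ for every $k$, which
proves \eqref{eq:hopf}.

Expand the powers of $P_k=P_{k-1}+2^{-k-1}\mu_k$ and keep the terms with
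exactly one factor $\mu_k$. This gives
$\rho_k\ge\frac14\rho_{k-1}\mu_k\rho_{k-1}$. Also, by subadditivity of
length,
\[
 \sum_g|g|\rho_{k-1}(g)\le2^k\sum_{j<k}2^{-j-1}r_j
 \le\frac{r_k}2\sum_{l\ge1}\Bigl(\frac\eta2\Bigr)^l\le\frac{\eta r_k}2.
\]
Hence $\rho_{k-1}(B_{\eta r_k})\ge\frac12$. Let $\gamma_k$ be the
normalized restriction of $\rho_{k-1}$ to $B_{\eta r_k}$. Then
$\gamma_k\mu_k\gamma_k\le16\rho_k$, and \eqref{eq:hopf} completes the proof.
\end{proof}

\begin{corollary}[Model averages]\label{cor:nu}
Let $0<\tau\le1/40$ and $L\ge1/\tau$. There are symmetric probability
measures $\nu_n$, $n\ge1$, with
\[
 \supp\nu_n\subseteq B_{(1+10\tau)Ln},\qquad
 \|\nu_n\|_\infty\le e^{-(1+3\tau)hLn},
\]
such that $\nu^*f=\sup_n\nu_n|f|$ is bounded on $L^p$ for every $p>1$,
uniformly over all actions. In probability-preserving actions,
$\nu_nf\to\E f$ almost everywhere for every $f\in L^2$.
\end{corollary}

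\begin{proof}
Let $r_k=(1+\tau)^k$, and let $\mu_k$ be uniform on $B_{r_k}$. Take
$\gamma_k$ from Lemma~\ref{lem:smooth} with $\eta=\tau$. Let $\alpha_k$ be
the mean of the powers $\mu^i$, $0\le i\le\tau r_k$. Given $n$, let $k$ be
least with $r_k\ge(1+4\tau)Ln$, and put
\[
 \nu_n=\alpha_k\gamma_k\mu_k\gamma_k\alpha_k .
\]
Its support lies in the ball of radius
$(1+4\tau)^2(1+\tau)Ln\le(1+10\tau)Ln$. Also
$\|\nu_n\|_\infty\le|B_{r_k}|^{-1}\le e^{-h(r_k-1)}$, and
$r_k-1\ge(1+3\tau)Ln$.

The maximal operator of $(\alpha_k)$ is bounded on $L^p$ by the
Hopf--Dunford--Schwartz theorem. That of $(\gamma_k\mu_k\gamma_k)$ is
bounded by Lemma~\ref{lem:smooth} and interpolation. The operator $\nu^*$
is dominated by a composition of three such operators.

If $f=f_0+(I-\mu)u$ with $f_0$ invariant and $u$ bounded, then
$\alpha_kf\to f_0$ uniformly, and hence $\nu_nf\to f_0=\E f$. Such functions
are dense in $L^2$, because $\mu$ is self-adjoint and its fixed vectors are
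the invariant functions. The maximal inequality extends the convergence to
all of $L^2$.
\end{proof}

\subsection{Approximation in all representations}
For a finitely supported real function $a$ on $G$, let
\[
 \|a\|_*=\sup_\pi\Bigl\|\sum_ga(g)\pi(g)\Bigr\|,
\]
where $\pi$ ranges over orthogonal representations on real Hilbert spaces.
This norm is submultiplicative and is unchanged by $a\mapsto\check a$. It
dominates the norm of $a$ on $L^2(X)$ for every action, and
\begin{equation}\label{eq:mass}
 \Bigl|\sum_ga(g)\Bigr|\le\|a\|_*\le\|a\|_1 .
\end{equation}

Let $\Phi$ be the set of functions $g\mapsto\langle\pi(g)v,v'\rangle$ with
$\|v\|,\|v'\|\le1$. Then $\|a\|_*=\sup_{\phi\in\Phi}\langle a,\phi\rangle$.
The functions in $\Phi$ take values in $[-1,1]$. The set $\Phi$ contains
$\pm1$, is convex (by direct sums), and is closed under products (by tensor
products).

The next lemma replaces a density by a set. The use of a factorization
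$g=uv$ is inspired by derandomized squaring~\cite{RV}, and the passage to
signs is the standard one for the cut norm~\cite{AN}.

\begin{lemma}[Rounding]\label{lem:round}
Let $r$ be a positive integer, and let $\theta:G\to[0,1]$ be symmetric and
supported on $B_{2r}$. There is a symmetric set $D\subseteq\supp\theta$ with
\[
 \|\one_D-\theta\|_*\le C_0\bigl(\sqrt{|B_r|\,\|\theta\|_1}+|B_r|\bigr),
\]
where $C_0$ is an absolute constant.
\end{lemma}

\begin{proof}
Put each pair $\{g,g^{-1}\}$ in $D$ independently with probability
$\theta(g)$, and let $a=\one_D-\theta$. For each $g\in B_{2r}$ fix a
factorization $g=u_gv_g$ with $u_g,v_g\in B_r$. We have
$\langle\pi(g)v,v'\rangle=\langle\pi(v_g)v,\pi(u_g)^{-1}v'\rangle$. So
Grothendieck's inequality gives
\[
 \|a\|_*\le C\max_{\sigma,\sigma'\in\{\pm1\}^{B_r}}
 \sum_ga(g)\sigma(u_g)\sigma'(v_g).
\]
Fix $\sigma,\sigma'$ and group $g$ with $g^{-1}$. The sum becomes a sum of
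independent centered variables, bounded by $2$, with total variance at most
$4\|\theta\|_1$. Bernstein's inequality and a union bound over the
$4^{|B_r|}$ choices of signs show that the asserted bound holds with
positive probability.
\end{proof}

In the other direction, we must replace the forced part of a ball by a
density. We use a version of the dense model theorem of Green and
Tao~\cite{GT}, with the duality proof of Gowers~\cite{Gowers} and of
Reingold, Trevisan, Tulsiani and Vadhan~\cite{RTTV}.

\begin{lemma}[Dense model]\label{lem:dense}
Let $E$ be a symmetric set, and let $Z\ge\one_E$ and $\Theta\ge0$ be
finitely supported, with $\Theta$ symmetric. Suppose that, for some $N>0$
and $t\ge1$,
\[
 \|\Theta\|_1\le2N,\qquad\|Z-\Theta\|_*\le e^{-t}N .
\]
Then there is a symmetric function $u$ with $0\le u\le\Theta$ and
$\|\one_E-u\|_*\le CN/t$, where $C$ is an absolute constant.
\end{lemma}

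\begin{proof}
By the minimax theorem,
\[
 \min_{0\le u\le\Theta}\|\one_E-u\|_*
 =\sup_{\phi\in\Phi}\bigl(\langle\one_E,\phi\rangle-\langle\Theta,\phi_+\rangle\bigr)
 \le\sup_{\phi\in\Phi}\langle Z-\Theta,\phi_+\rangle .
\]
The Chebyshev coefficients of $x_+$ on $[-1,1]$ are $O(j^{-2})$. Truncating
the series at degree $k$ gives a polynomial $q$ with $|q(x)-x_+|\le C/k$ on
$[-1,1]$. The absolute values of its coefficients have sum at most $C3^k$.
Every power of $\phi$ lies in $\Phi$, and $\|Z\|_1\le3N$ by
\eqref{eq:mass}. Therefore
\[
 \langle Z-\Theta,\phi_+\rangle\le CN/k+C3^ke^{-t}N .
\]
Take $k=\lceil t/2\rceil$, and replace the minimizer $u$ by
$(u+\check u)/2$.
\end{proof}

\subsection{The sets $F_n$}
Assume that $h>0$ and, as we may, that $\varepsilon\le1/4$. Put
\[
 \tau=\varepsilon/10,\qquad\kappa=\tau/2,\qquad\xi_n=\exp(-n^{3/4}).
\]
First choose $K$ so large that
\begin{equation}\label{eq:K}
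 \sum_{m\ge1}\frac{w(m)}{\xi_m}\le10^{-4},\qquad
 40\,n\,w(\kappa n)\le\frac{\xi_n}{10}\quad(n\ge1).
\end{equation}
For an integer $L\ge1/\tau$, put $H=hL$ and
$\varrho_n=\lceil(1+\varepsilon)Ln/2\rceil$. Define $N_n$ by \eqref{eq:N}
with $\Lambda=(1+\tau)H$. Choose $L$ so large that, for all $n\ge1$, each of
\begin{equation}\label{eq:L}
 |B_{Ln}|,\qquad 6e^{-\tau Hn}N_n,\qquad
 C_0\bigl(\sqrt{2N_n|B_{\varrho_n}|}+|B_{\varrho_n}|\bigr)
\end{equation}
is at most $\xi_nN_n/10$. This is possible because, for large $L$ and all
$n\ge1$,
\[
 |B_{Ln}|\le e^{(1+\tau/2)Hn},\qquad|B_{\varrho_n}|\le e^{0.8Hn},\qquad
 N_n\ge e^{(1+3\tau/4)Hn},
\]
so that each quantity in \eqref{eq:L} is at most $Ce^{-\tau Hn/4}N_n$. Let
$\nu_n$ be the measures of Corollary~\ref{cor:nu}.

Along with $F_n$ we construct a majorant $V_n\ge\one_{F_n}$. The majorants
define linear operators on finitely supported functions by
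\[
 \cT_ma=2(V_ma+aV_m),\qquad\cC_0=\mathrm{Id},\qquad
 \cC_j=\sum_{m=1}^j\cT_m\cC_{j-m}.
\]
The function that $\one_{F_n}$ will approximate is
\begin{equation}\label{eq:Theta}
 \Theta_n=\sum_{0\le j\le\kappa n}N_{n-j}\,\cC_j\nu_{n-j}.
\end{equation}
It depends only on the $V_m$ with $m<n$.

\begin{proposition}\label{prop:F}
There are symmetric sets $F_n$ and symmetric functions $V_n$, $n\ge1$, such
that
\begin{enumerate}
\item[(a)] $B_{Ln}\subseteq F_n$, and $F_mF_{n-m}\subseteq F_n$ for $0<m<n$;
\item[(b)] $\one_{F_n}\le V_n$, $\supp V_n\subseteq B_{(1+\varepsilon)Ln}$,
and $\|V_n\|_1\le5N_n$;
\item[(c)] $\|V_n-2\Theta_n\|_*\le\xi_nN_n$;
\item[(d)] $\|\one_{F_n}-\Theta_n\|_*\le Cn^{-3/4}N_n$, with an absolute
constant $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n\ge1$, and suppose that the construction is complete for all smaller
indices.

\medskip\noindent{\it Step 1: the size of $\Theta_n$.}
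For $j<n$, the operator $\cC_j$ preserves symmetric functions and has the
form
\[
 \cC_ja=\sum_{g,g'}c_j(g,g')\,gag',
\]
where $c_j\ge0$ is supported on pairs with
$|g|+|g'|\le(1+\varepsilon)Lj$. We have $\|c_0\|_1=1$, and we claim that
\begin{equation}\label{eq:cj}
 \|c_j\|_1\le40N_j\qquad(1\le j<n).
\end{equation}
Indeed, by (b), induction on $j$, and \eqref{eq:jump},
\[
 \|c_j\|_1\le20N_j+800\sum_{0<m<j}N_mN_{j-m}
 \le N_j\Bigl(20+1600\sum_mw(m)\Bigr)\le40N_j .
\]
Hence $\Theta_n$ is symmetric, is supported on $B_{(1+\varepsilon)Ln}$, and
satisfies
\begin{equation}\label{eq:Theta-size}
 N_n\le\|\Theta_n\|_1\le N_n\Bigl(1+40\sum_jw(j)\Bigr)\le2N_n .
\end{equation}
Since $(1+3\tau)(1-\kappa)\ge1+2\tau$, Corollary~\ref{cor:nu} also gives
\begin{equation}\label{eq:Theta-sup}
 \|\Theta_n\|_\infty\le2N_n\max_{j\le\kappa n}\|\nu_{n-j}\|_\infty
 \le2e^{-\tau Hn}\le1 .
\end{equation}

\medskip\noindent{\it Step 2: the forced elements.}
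Define
\[
 E_n=B_{Ln}\cup\bigcup_{0<m<n}F_mF_{n-m},\qquad
 Z_n=\one_{B_{Ln}}+N_n\nu_n+\frac12\sum_{1\le m\le n/2}\cT_mV_{n-m}.
\]
Both are symmetric, and $\one_{E_n}\le Z_n$. We compare $Z_n$ with
$\Theta_n$ by way of
\[
 Y_n=N_n\nu_n+\sum_{1\le m\le n/2}\cT_m\Theta_{n-m}.
\]
We have $\xi_{n-m}\le\xi_n/\xi_m$. Using (b), (c), \eqref{eq:jump},
\eqref{eq:K} and \eqref{eq:L}, we obtain
\[
 \|Z_n-Y_n\|_*\le|B_{Ln}|+10\sum_{m\le n/2}N_m\xi_{n-m}N_{n-m}
 \le\frac{\xi_nN_n}5 .
\]

By \eqref{eq:Theta}, the function $Y_n-N_n\nu_n$ is the sum of the terms
\[
 N_{n-m-i}\,\cT_m\cC_i\nu_{n-m-i},\qquad
 1\le m\le n/2,\quad0\le i\le\kappa(n-m).
\]
Every pair with $m\ge1$ and $m+i\le\kappa n$ occurs in this range, and
those terms add up to $\Theta_n-N_n\nu_n$. For the remaining pairs,
$j=m+i$ satisfies $\kappa n<j\le3n/4$. Their terms with a given $j$ add up
to at most $N_{n-j}\cC_j\nu_{n-j}$. For such $j$ we have
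$\min(j,n-j)\ge\kappa n$, so
\[
 \|Y_n-\Theta_n\|_1\le40\sum_{\kappa n<j\le3n/4}N_jN_{n-j}
 \le40\,n\,w(\kappa n)N_n\le\frac{\xi_nN_n}{10}.
\]
Therefore
\begin{equation}\label{eq:Z}
 \|Z_n-\Theta_n\|_*\le\tfrac12\xi_nN_n,
\end{equation}
and in particular $|E_n|\le\|Z_n\|_1\le3N_n$. Lemma~\ref{lem:dense}, with
$t=n^{3/4}$, gives a symmetric function $u_n$ such that
\begin{equation}\label{eq:u}
 0\le u_n\le\Theta_n,\qquad\|\one_{E_n}-u_n\|_*\le Cn^{-3/4}N_n .
\end{equation}

\medskip\noindent{\it Step 3: the new elements.}
Let $\theta=(\Theta_n-u_n)\one_{G\setminus E_n}$. By \eqref{eq:Theta-sup},
it takes values in $[0,1]$, and
\[
 \|\theta-(\Theta_n-u_n)\|_1\le\|\Theta_n\|_\infty|E_n|\le6e^{-\tau Hn}N_n .
\]
Apply Lemma~\ref{lem:round} to $\theta$ with $r=\varrho_n$. By
\eqref{eq:L}, we obtain a symmetric set
$D_n\subseteq\supp\Theta_n\setminus E_n$ with
\begin{equation}\label{eq:D}
 \|\one_{D_n}+u_n-\Theta_n\|_*\le\tfrac15\xi_nN_n .
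\end{equation}
Put
\[
 F_n=E_n\cup D_n,\qquad V_n=Z_n+\one_{D_n}+u_n .
\]
Property (a) and the first two assertions of (b) hold by construction.
Adding \eqref{eq:Z} and \eqref{eq:D} gives (c). Then \eqref{eq:mass} and
\eqref{eq:Theta-size} give $\|V_n\|_1\le5N_n$. Since $E_n$ and $D_n$ are
disjoint, \eqref{eq:u} and \eqref{eq:D} give (d).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $d$ be the metric that Lemma~\ref{lem:metric} associates with the sets
$F_n$, where $L'=(1+\varepsilon)L$. It satisfies the stated bounds. By (d),
\eqref{eq:mass} and \eqref{eq:Theta-size}, we have $|F_n|\ge N_n/2$ for all
large $n$. Hence
\begin{equation}\label{eq:beta-F}
 \beta_{Ln}\le CN_n^{-1}\one_{F_n}\le CN_n^{-1}V_n\qquad(n\ge1).
\end{equation}

Put $b_0=c_0$, and $b_j=w(j)c_j/N_j$ for $j\ge1$. By \eqref{eq:cj},
$\sum_j\|b_j\|_1\le2$. By \eqref{eq:jump} and \eqref{eq:Theta}, every $f$
satisfies
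\begin{equation}\label{eq:mixture}
 N_n^{-1}|\Theta_nf|\le\sum_{j\le\kappa n}\sum_{g,g'}b_j(g,g')\,
 \bigl|g\nu_{n-j}g'f\bigr| .
\end{equation}
Bound each term by $b_j(g,g')\,g\nu^*(g'f)$. Corollary~\ref{cor:nu} then
shows that $\sup_nN_n^{-1}\Theta_n|f|$ has $L^p$ norm at most
$C_p\|f\|_p$.

The operator $N_n^{-1}(V_n-2\Theta_n)$ has norm at most $\xi_n$ on $L^2$,
by (c), and at most $9$ on $L^1$ and $L^\infty$. By interpolation, its
norms on $L^p$ are summable over $n$ for every $1<p<\infty$. Together with
\eqref{eq:beta-F}, this proves (1).

For (2), let $f$ be bounded with $\E f=0$. Then $\E(g'f)=0$ for every $g'$,
so each term in \eqref{eq:mixture} tends to zero almost everywhere, by
Corollary~\ref{cor:nu}. By dominated convergence,
$N_n^{-1}\Theta_nf\to0$ almost everywhere. By (d),
\[
 \sum_nN_n^{-2}\|(\one_{F_n}-\Theta_n)f\|_2^2
 \le C\sum_nn^{-3/2}\|f\|_2^2<\infty .
\]
Hence $N_n^{-1}\one_{F_n}f\to0$, and so $\beta_{Ln}f\to0$, almost
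everywhere. This proves almost everywhere convergence for bounded
functions. The maximal inequality (1) extends it to $L^p$, and gives
convergence in norm.
\end{proof}

\section{Word metrics on non-amenable groups}\label{sec:B}

\subsection{The generating set}
Let $(X_n)$ be the random walk on $G$ with step distribution $\mu$. We use
the following theorem of Derriennic and of Kaimanovich and Vershik.

\begin{theorem}[Shannon theorem \cite{Der,KV}]\label{thm:shannon}
There is a constant $\hh\ge0$ such that $-n^{-1}\log\mu^n(X_n)\to\hh$
almost surely.
\end{theorem}

As in Thom's paper~\cite{Thom}, our generating set is a level set of a
convolution power. We place the level just below the typical value. This
makes Guivarc'h's inequality between entropy, drift and growth almost an
equality, as it is for the Green metric~\cite{BHM}.

\begin{proposition}\label{prop:T}
For every $\delta>0$ there are $k\ge1$ and a finite symmetric generating
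set $T\ni e$ whose ball averages satisfy
\[
 \beta_n\le e^{2\delta kn}\mu^{kn}\qquad(n=0,1,2,\dots).
\]
\end{proposition}

\begin{proof}
For large $k$, put
\[
 T=\{g:\mu^k(g)\ge e^{-(\hh+\delta)k}\}.
\]
This set is finite and symmetric. By Theorem~\ref{thm:shannon}, the
probability $q_k$ that $X_k\notin T$ tends to zero.

Let $c=\min\{1/2,\delta/(4\log s)\}$. We check that $B_{ck}\subseteq T$ for
large $k$. For even $j$, the function $\mu^j$ attains its maximum at $e$, by
the Cauchy--Schwarz inequality. So Theorem~\ref{thm:shannon} gives
$\mu^j(e)\ge e^{-(\hh+\delta/2)j}$ for large even $j$. Choose an even $j$
with $ck\le k-j<ck+2$. For $g\in B_{ck}$ and large $k$,
\[
 \mu^k(g)\ge\mu^j(e)\mu^{k-j}(g)\ge e^{-(\hh+\delta/2)k}s^{-ck-2}
 \ge e^{-(\hh+\delta)k}.
\]
Thus $T$ contains $e$ and generates $G$, and $B_k\subseteq T^J$ with
$J=\lceil2/c\rceil$, which does not depend on $k$.

The element $X_{kn}$ is a product of $n$ independent copies of $X_k$. Each
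has expected $T$-length at most $1+Jq_k$. Let $\sigma>1+Jq_k$. By the law of
large numbers, $X_{kn}\in T^{\lfloor\sigma n\rfloor}$ with probability
tending to $1$ as $n\to\infty$. Theorem~\ref{thm:shannon} then gives
\[
 |T^{\lfloor\sigma n\rfloor}|\ge e^{(\hh-o(1))kn}.
\]
Hence the exponential growth rate of $T$ is at least $\hh k/(1+Jq_k)$. Fix
$k$ so large that this is at least $(\hh-\delta)k$. By
submultiplicativity, $|T^n|\ge e^{(\hh-\delta)kn}$ for every $n$. Finally,
\[
 \one_{T^n}\le(\one_T)^n\le e^{(\hh+\delta)kn}\mu^{kn}.
\]
Dividing by $|T^n|$ proves the proposition.
\end{proof}

\subsection{Maximal inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
By Kesten's theorem~\cite{Kesten}, the norm $\rho$ of $\mu$ on $\ell^2(G)$
is less than $1$. Choose $\delta$ with $e^{2\delta}\rho<1$, and apply
Proposition~\ref{prop:T}. Since the kernels are nonnegative,
$\|\beta_n\|\le\vartheta^n$ with $\vartheta=(e^{2\delta}\rho)^k$. By
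interpolation, the norms of $\beta_n$ on $\ell^p$ are summable for every
$1<p<\infty$. Hence $M_{d_T}$ is bounded on $\ell^p$.

For \eqref{eq:llogl} we may assume that $f\ge0$ and $\lambda=1$. Let $f_n'$
and $f_n''$ be the restrictions of $f$ to $\{1/2<f\le\vartheta^{-n}\}$ and
$\{f>\vartheta^{-n}\}$. Then
$\beta_nf\le\frac12+\beta_nf_n'+\beta_nf_n''$, and
\[
 \sum_n\|\beta_nf_n'\|_2^2\le\sum_n\vartheta^n\|f\|_1,\qquad
 \sum_n\|\beta_nf_n''\|_1\le C\sum_xf(x)(1+\log^+f(x)).
\]
Apply Chebyshev's inequality to both at the level $1/4$.
\end{proof}

\begin{corollary}[Kazhdan groups]\label{cor:T}
Every infinite discrete group with property~{\rm(T)} has a word metric with
the following property. For each $1<p<\infty$ there are $\vartheta_p<1$ and
$C_p$ such that, in every weakly mixing probability-preserving action,
\[
 \Bigl\|\sup_{n\ge0}\vartheta_p^{-n}\Bigl|\beta_nf-\int f\,d\mm\Bigr|\Bigr\|_p
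 \le C_p\|f\|_p .
\]
\end{corollary}

\begin{proof}
Such a group is finitely generated, and there is $\rho<1$ that bounds the
norm of $\mu$ in every representation without nonzero invariant vectors. By
weak mixing, $L^2_0\otimes L^2_0$ is such a representation, where $L^2_0$
consists of the real functions of mean zero. Apply
Proposition~\ref{prop:T} with $e^{2\delta}\rho<1$. For unit vectors
$v,v'\in L^2_0$,
\[
 \langle\beta_nv,v'\rangle^2\le\sum_g\beta_n(g)\langle gv,v'\rangle^2
 \le e^{2\delta kn}\langle\mu^{kn}(v\otimes v),v'\otimes v'\rangle
 \le(e^{2\delta}\rho)^{kn}.
\]
By interpolation, the norm of $\beta_n-\E$ on $L^p$ is at most
$2\vartheta_p^{2n}$ for some $\vartheta_p<1$. Bound the supremum by the sum.
\end{proof}

\section{Weak type $(1,1)$}\label{sec:C}

In this section $X=G$, with counting measure.

\subsection{The Green metric}
Rochberg and Taibleson~\cite{RT} obtained weak type $(1,1)$ on trees from
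the Green operator. On a general non-amenable group the same idea works for
the Green metric of Blach\`ere and Brofferio~\cite{BB}.

\begin{proposition}\label{prop:green}
Let $G$ be non-amenable, and let $q(g)$ be the probability that $(X_n)$
visits $g$. Then $d(x,y)=-\log q(x^{-1}y)$ is a left-invariant metric,
bi-Lipschitz equivalent to $d_S$, and $M_d$ has weak type $(1,1)$.
\end{proposition}

\begin{proof}
Let $\rho<1$ be the norm of $\mu$ on $\ell^2(G)$, and let
$\mathcal G=\sum_{n\ge0}\mu^n$. Then $q=\mathcal G/\mathcal G(e)\le\mathcal G$,
so $q$ is symmetric. The Markov property gives $q(gg')\ge q(g)q(g')$, and
transience gives $q(g)<1$ for $g\ne e$. Also
$s^{-|g|}\le q(g)\le\rho^{|g|}/(1-\rho)$. This proves the assertions about
$d$.

Let $F$ be the $d$-ball of radius $r$ about $e$. The walk leaves $F$ almost
surely. Just before it first does so, it is at a point $g\in F$ with
$d(e,g)>r-\log s$, that is, with $q(g)<se^{-r}$. A union bound gives
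$1\le|F|se^{-r}$. Since $q\ge e^{-r}$ on $F$, we get
$\beta_r\le s\mathcal G$, and hence $M_df\le s\mathcal G|f|$.

It remains to apply the usual truncation argument to $\mathcal G$. Let
$0\le f\in\ell^1(G)$, and put $u=\mathcal Gf\in\ell^2(G)$ and
$v=\min(u,\lambda)$. Since $(u(x)-u(y))(v(x)-v(y))\ge(v(x)-v(y))^2$,
\[
 \lambda\|f\|_1\ge\langle(I-\mu)u,v\rangle\ge\langle(I-\mu)v,v\rangle
 \ge(1-\rho)\lambda^2|\{u\ge\lambda\}| .\qedhere
\]
\end{proof}

\subsection{Sparse sets in a metabelian subgroup}
For the rest of the section, $G$ contains a finitely generated metabelian
subgroup $\Gamma$ of exponential growth. The following lemma is implicit in
the work of Milnor and Wolf~\cite{Milnor,Wolf}.

\begin{lemma}\label{lem:milnor}
There are $a,t\in\Gamma$ such that the elements $y_i=t^iat^{-i}$ commute
and, for every $r$, the $2^r$ products
$y_0^{e_0}\cdots y_{r-1}^{e_{r-1}}$, $e_i\in\{0,1\}$, are distinct.
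\end{lemma}

\begin{proof}
The abelian group $A_0=[\Gamma,\Gamma]$ is a finitely generated
$\Z[\Gamma/A_0]$-module. Suppose that two of the products coincide for each
$a\in A_0$ and $t\in\Gamma$. Then $a$ is annihilated by a nonzero
polynomial in $t$ with coefficients in $\{0,\pm1\}$, so the $y_i$ generate
a finitely generated group. Applying this in turn to finitely many
generators $t$ of $\Gamma$ shows that $A_0$ is finitely generated.

If every $t$ acted on $A_0\otimes\mathbb C$ with eigenvalues of modulus $1$,
these would be roots of unity, and $\Gamma$ would be virtually nilpotent.
So some $t$ has an eigenvalue of modulus different from $1$. After replacing
$t$ by a power, the modulus exceeds $2$. Choose $a$ on which a corresponding
eigenfunctional is nonzero. That functional separates all the products, a
contradiction.
\end{proof}

The next proof adapts the argument of LaVictoire~\cite{LaV} for random
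subsets of $\Z$; see also \cite{UZ,Christ}.

\begin{proposition}\label{prop:sparse}
There are constants $N_*$ and $C_1$ with the following property. If
$N_1\ge N_*$ and $N_{n+1}\ge2N_n$ for all $n$, then there are symmetric sets
$D_n\subseteq B_{C_1\log N_n}$ with $N_n/2\le|D_n|\le4N_n$ such that
$f\mapsto\sup_nN_n^{-1}\one_{D_n}|f|$ has weak type $(1,1)$.
\end{proposition}

\begin{proof}
Let $A$ be the abelian group generated by the $y_i$. We use additive
notation inside $A$, and write $2U=U+U$ and $3U=U+U+U$.

\medskip\noindent{\it Step 1: measures with small tripling.}
For positive integers $r,M$, put
\[
 \Pi_r(M)=\Bigl\{\sum_{0\le i<r}e_iy_i:e_i\in\Z,\ |e_i|\le M\Bigr\}.
\]
Its elements have the form $a^{e_0}t\cdots a^{e_{r-1}}t\,t^{-r}$. So
$\Pi_r(M)\subseteq B_{c_Mr}$, where $c_M=M|a|+2|t|$. The sequence
$|\Pi_r(M)|$ is submultiplicative in $r$, and its exponential growth rate
satisfies $\log2\le\omega(M)\le\log(2M+1)$. Thus $\omega(3^j)$ grows at most
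linearly in $j$, and we can fix $M$ with $\omega(3M)\le1.01\,\omega(M)$.

Let $r_0=10$, $r_{k+1}=\lceil1.1r_k\rceil$, and $Q_k=e^{\omega(M)r_k}$.
Apply Lemma~\ref{lem:smooth} to the uniform measures $\mu_k$ on
$\Pi_{r_k}(M)$, with radii $c_Mr_k$ and a small $\eta\le0.1$. Put
$\sigma_k=\gamma_k\mu_k\gamma_k$ and $U_k=\supp\sigma_k$. Then $U_k$ is a
symmetric subset of $A\cap B_{2c_Mr_k}$, and $\|\sigma_k\|_\infty\le1/Q_k$.
Since $A$ is abelian,
\begin{equation}\label{eq:triple}
 |3U_k|\le|\Pi_{r_k}(3M)|\,|B_{6\eta c_Mr_k}|\le Q_k^{1.02}
\end{equation}
for all large $k$, provided that $\eta$ is small enough.

\medskip\noindent{\it Step 2: sampling.}
Given $n$, let $k=k(n)$ be least with $Q_k\ge N_n$, and write $N=N_n$ and
$Q=Q_k$. If $N_*$ is large, then $k$ is large and $Q^{0.8}\le N\le Q$. Form
$R_n\subseteq U_k$ by including each $x$ independently with probability
$N\sigma_k(x)$. Put $b_n=\one_{R_n}-N\sigma_k$.

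For $x\ne0$, we have $(\check b_nb_n)(x)=\sum_yb_n(y)b_n(y+x)$. The graph
joining $y$ to $y\pm x$ is $3$-colorable, so this sum splits into three
sums of independent centered terms. The terms are bounded by $1$ and have
total variance at most $N^2/Q$. By Bernstein's inequality, the sum exceeds
$N^2Q^{-1.1}$ in absolute value with probability at most $6\exp(-cQ^{0.4})$,
where $c>0$ is absolute. It vanishes unless $x\in2U_k$, and
$|2U_k|\le Q^{1.02}$. So, for $N_*$ large, we can fix $R_n$ with
$N/2\le|R_n|\le2N$ and
\begin{equation}\label{eq:auto}
 |\check b_nb_n|\le3N\one_{\{0\}}+N^2Q^{-1.1}\one_{2U_k}.
\end{equation}
Here we used $(\check b_nb_n)(0)\le|R_n|+N^2/Q\le3N$.

\medskip\noindent{\it Step 3: the weak type estimate.}
Let $0\le f\in\ell^1(G)$. For the indices $k$ that occur, put
$W_k=\{\one_{2U_k}f>Q_k^{1.05}\}$. On $W_kU_k$ we have
$\one_{3U_k}f>Q_k^{1.05}$, so \eqref{eq:triple} gives
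$|W_kU_k|\le Q_k^{-0.03}\|f\|_1$. Therefore the set
\[
 \Omega=\bigcup_n\{f>N_n\}R_n^{-1}\ \cup\ \bigcup_kW_kU_k
\]
satisfies
$|\Omega|\le\sum_n2N_n|\{f>N_n\}|+C\|f\|_1\le C\|f\|_1$.

Let $f_n$ be the restriction of $f$ to $\{f\le N_n\}\setminus W_{k(n)}$.
Outside $\Omega$,
\[
 N_n^{-1}\one_{R_n}f=N_n^{-1}\one_{R_n}f_n
 \le\sigma_{k(n)}f+N_n^{-1}|b_nf_n| .
\]
The supremum of the first term has weak type $(1,1)$ by
Lemma~\ref{lem:smooth}. For the second, \eqref{eq:auto} gives
\[
 \sum_nN_n^{-2}\|b_nf_n\|_2^2
 \le\sum_n\bigl(3N_n^{-1}\|f_n\|_2^2+Q_{k(n)}^{-0.05}\|f\|_1\bigr)
 \le C\|f\|_1,
\]
because $f_n\le N_n\le Q_{k(n)}$ and $N_n$ grows geometrically. Hence
\[
 \bigl|\{\sup\nolimits_nN_n^{-1}\one_{R_n}f>2\}\bigr|\le C\|f\|_1,
\]
and scaling gives weak type $(1,1)$. The same proof applies to $R_n^{-1}$,
since $b_n\check b_n=\check b_nb_n$. Take $D_n=R_n\cup R_n^{-1}$.
\end{proof}

\subsection{The sets $F_n$}
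Let $\|u\|_{1,\infty}=\sup_\lambda\lambda|\{|u|>\lambda\}|$. We use the
following inequality of Stein and Weiss \cite[Lemma~2.3]{SW}: if
$\|u_i\|_{1,\infty}\le1$, $c_i>0$ and $\sum_ic_i\le1$, then
\begin{equation}\label{eq:SW}
 \Bigl\|\sum_ic_iu_i\Bigr\|_{1,\infty}\le2\sum_ic_i\Bigl(2+\log\frac1{c_i}\Bigr).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The non-amenable case is Proposition~\ref{prop:green}. In the other case,
define $N_n$ by \eqref{eq:N} with $\Lambda=2K$. Take $K$ so large that
\begin{equation}\label{eq:K2}
 e^K\ge\max(N_*,2s),\qquad\sum_{m\ge1}w(m)(2+2Km)\le10^{-2}.
\end{equation}
Then $N_1=e^K$, $N_{n+1}\ge e^KN_n$, and $|B_n|\le2^{-n}N_n$. Take $D_n$
from Proposition~\ref{prop:sparse}, and define recursively
\[
 F_n=B_n\cup D_n\cup\bigcup_{0<m<n}F_mF_{n-m}.
\]
These sets satisfy the hypotheses of Lemma~\ref{lem:metric} with $L=1$ and
$L'=1+2KC_1$. The resulting metric $d$ is bi-Lipschitz equivalent to $d_S$.
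By induction and \eqref{eq:jump},
\[
 N_n/2\le|F_n|\le5N_n+72N_n\sum_mw(m)\le6N_n .
\]
So it suffices to bound the weak type $(1,1)$ constant $C_R$ of
\[
 \cM_Rf=\max_{1\le n\le R}N_n^{-1}\one_{F_n}|f|
\]
independently of $R$. Each $C_R$ is finite.

The operator $\cM'f=\sup_nN_n^{-1}(\one_{B_n}+\one_{D_n})|f|$ has a finite
weak type $(1,1)$ constant $C'$, by Proposition~\ref{prop:sparse} and the
bound on $|B_n|$. The definition of $F_n$ and \eqref{eq:jump} give
\[
 \cM_Rf\le\cM'f+\sum_{m\le R/2}\ \sum_{g\in F_m}\frac{w(m)}{N_m}
 \bigl(g\cM_Rf+\cM_R(gf)\bigr).
\]
Both $g\cM_Rf$ and $\cM_R(gf)$ have $\|\cdot\|_{1,\infty}$ at most
$C_R\|f\|_1$. Also $\log(N_m/w(m))\le2Km$. By \eqref{eq:SW} and
\eqref{eq:K2}, the double sum has $\|\cdot\|_{1,\infty}$ at most
\[
 24\,C_R\|f\|_1\sum_mw(m)(2+2Km)\le\tfrac14C_R\|f\|_1 .
\]
Thus $C_R\le2C'+C_R/2$, and $C_R\le4C'$ for every $R$.
\end{proof}

\section{Further remarks}\label{sec:remarks}

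\subsection{The distortion is necessary}
Fujiwara's construction survives perturbations of the metric by a factor
$1+o(1)$. So Theorem~\ref{thm:A} is sharp in the following sense.

\begin{proposition}\label{prop:sharp}
Let $G=(\Z/2\Z)\wr\Z$, and let $S$ be the switch--walk--switch generating
set of {\rm\cite{F}}. Let $d$ be a left-invariant metric with
$d(e,g)/|g|\to1$ as $|g|\to\infty$. Then $M_d$ does not have weak type
$(p,p)$ on $G$ for any $1\le p<\infty$.
\end{proposition}

\begin{proof}
An element of $G$ consists of a lamp configuration and a cursor position
$j$. By the proof of \cite[Lemma~2.1]{F}, the ball $B_R$ contains at most
$2(R+1)^22^{(R+|j|)/2}$ elements with cursor $j$. Also
$|B_R|\ge2^{\lfloor R\rfloor}$.

Fix $0<\delta<1/4$. For large $r$, the $d$-ball of radius $r$ about $e$ lies
between $B_{(1-\delta)r}$ and $B_{(1+\delta)r}$. It has
$O(r^32^{(1-3\delta/2)r})$ elements with $|j|\le(1-4\delta)r$, which is a
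negligible proportion. Inversion preserves the ball and changes the sign of
$j$. So at least a third of the ball has
$(1-4\delta)r\le j\le(1+\delta)r$.

Let $H_N$ and $H_N'$ consist of the elements whose lamps are supported in
$[-3N,3N]$ and whose cursor lies in $[-4\delta N,\delta N]$ and
$[-N,-N/2]$, respectively. At a point of $H_N'$ with cursor $-r$, use the
radius $r$. This gives $M_d\one_{H_N}\ge1/3$ on $H_N'$ for large $N$. But
$|H_N'|/|H_N|\to1/(10\delta)$, and $\delta$ is arbitrary.
\end{proof}

\subsection{What is not proved here}
The metrics in Theorems~\ref{thm:A} and~\ref{thm:C} are not word metrics in
general. They therefore say nothing about the other generating sets of the
groups in \cite{F}.

Theorem~\ref{thm:B} reaches $L\log L$ but not $L^1$. We do not know whether
every non-amenable group has a word metric for which $M_d$ has weak type
$(1,1)$. Nor do we know whether Theorem~\ref{thm:C} extends to all amenable
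groups of exponential growth.

Finally, exponential growth is what allows the new elements of $F_n$ to
outnumber the products of earlier balls. Our method gives no analogue of
Theorem~\ref{thm:A} for groups of intermediate growth.

\end{document}
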